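\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\newtheorem{conjecture}[subsubsection]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
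\newcommand{\cX}{\mathcal{X}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\Br}{\mathfrak{Br}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\FT}{\mathrm{FT}}
\newcommand{\cox}{\mathrm{cox}}
\newcommand{\Conc}{\mathrm{Conc}}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Spec}{Spec}

\title{Slice genus bounds from Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A family of plane curves with a generically smooth marked point determines a homomorphism from the smooth knot concordance group to $\ZZ$ that bounds the slice genus. We construct it from the matrix factorizations that Oblomkov and Rozansky attach to braids. We evaluate it on Coxeter knots in terms of intersection numbers on the punctual Hilbert scheme. On linear combinations of the torus knots $T_{n,n+1}$ the new bounds can exceed those from $\tau$, $\Upsilon$, $\nu^+$ and the Levine--Tristram signatures by an arbitrarily large factor.
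\end{abstract}

\maketitle

\section{Introduction}

Kronheimer and Mrowka \cite{KM93} proved that the smooth slice genus $g_4$ of a torus knot equals its Seifert genus. Knot homology later derived this theorem from homomorphisms defined on the smooth concordance group $\Conc$ \cite{OS03,Ra}. For a connected sum of torus knots of both signs the slice genus is still unknown in most cases \cite{Li10,LV}. The standard lower bounds come from the Levine--Tristram signatures $\sigma_\omega$, the function $\Upsilon$ \cite{OSS17} and the invariant $\nu^+$ \cite{HW}. In this paper we obtain new lower bounds from the Hilbert scheme of points in the plane.

Let $A=\CC[[t]]$, with fraction field $\KK$ and valuation $\val$. Fix a polynomial $W\in A[x,y]$ such that
\[W(0,0)=0,\qquad \kappa:=\val \partial_xW(0,0)<\infty .\]
Thus the curve $W=0$ is smooth at the origin for $t\neq0$, and it may be arbitrarily singular for $t=0$. The equation $W=0$ has a unique solution $x=\xi(y)\in y\KK[[y]]$. Let $V_m$ be the image of $A[x,y]$ in $\KK[y]/(y^m)$ under this substitution. It is a free $A$-module of rank $m$, so it defines an arc in the punctual Hilbert scheme of $m$ points. We set
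\[h_W(m):=\operatorname{length}_A\bigl(V_m/\langle 1,y,\dots,y^{m-1}\rangle\bigr).\]
This is the intersection number of the arc with the divisor of the section $1\wedge y\wedge\dots\wedge y^{m-1}$ of the determinant line bundle.

Let $\FT_m\in\Br_n$ be the full twist on the first $m$ strands, and let $\cox=\sigma_1\cdots\sigma_{n-1}$. For $m_1,\dots,m_l\le n$ the \emph{Coxeter knot} $K(\vec m)$ is the closure of $\FT_{m_1}\cdots\FT_{m_l}\cdot\cox$. Its genus is $\sum\binom{m_i}2$. These are the Coxeter knots of \cite{ORcox} with monotone nonnegative exponents, and they include the torus knots $T_{n,nk\pm1}$. In particular $K(n)=T_{n,n+1}$. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $W$ as above there is a homomorphism $\tau_W\colon\Conc\to\ZZ$ with the following properties.
\begin{enumerate}
\item $|\tau_W(K)|\le\kappa\, g_4(K)$ for every knot $K$.
\item $\displaystyle\tau_W(K(\vec m))=\sum_i\Bigl(\kappa\binom{m_i}2-h_W(m_i)\Bigr)$.
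\item If $K$ is an algebraic knot with multiplicity sequence $\vec m$, then $\tau_W(K)\le\tau_W(K(\vec m))$.
\end{enumerate}
\end{theorem}

Every branch of a plane curve gives such a family, by letting the marked point run into the singularity. In this case $h_W$ is expressed through the semigroup of the branch (proposition~\ref{prop:branch}). The curves $(x+t^{2r-1})^2=(y^a+t^2)^{2r-1}$ give the next statement, where $z_+=\max(z,0)$.

\begin{theorem}\label{thm:ar}
For all integers $a,r\ge1$ there is a homomorphism $\tau_{a,r}\colon\Conc\to\ZZ$ such that $|\tau_{a,r}|\le(2r-1)g_4$ and
\[\tau_{a,r}(K(\vec m))=\sum_i\Bigl((2r-1)\binom{m_i}2-\sum_{k\ge r}(m_i-ka)_+\Bigr).\]
\end{theorem}

For $r=1$ the value on $T_{n,n+1}$ is that of $-\frac a2\Upsilon(\frac2a)$. For $r\ge2$ the sum over $k$ starts later, and this lets us isolate its individual terms.

\begin{corollary}\label{cor:mult}
Let $K$ and $K'$ be connected sums of Coxeter knots, and let $m_i$ and $m'_j$ be the sizes of all their twists.
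\begin{enumerate}
\item For every integer $a\ge1$,
\[\Bigl|\sum_i(m_i-a)_+-\sum_j(m'_j-a)_+\Bigr|\le 6\,g_4(K\#-K').\]
\item If there is a cobordism of genus $g(K')-g(K)$ between $K$ and $K'$, then $\sum h_W(m_i)\le\sum h_W(m_j')$ for every $W$. Here $K$ may also have algebraic summands, which contribute their multiplicity sequences.
\end{enumerate}
\end{corollary}

The standard bounds do not imply the first inequality, whatever constant replaces $6$. Put
\[b(K)=\max\Bigl\{\sup_{0<s\le2}\frac{|\Upsilon_K(s)|}{s},\ \sup_\omega\frac{|\sigma_\omega(K)|}2\Bigr\},\]
where $\omega$ runs over the points of the unit circle that are not roots of the Alexander polynomial. We have $b(K)\ge|\tau(K)|$, and on combinations of torus knots every slice-torus invariant equals $\tau$.

\begin{theorem}\label{thm:gap}
For every $C>0$ there is an integral linear combination $K$ of the knots $T_{n,n+1}$ such that for all sufficiently large $N$
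\[g_4(NK)>C\cdot\max\{b(NK),\ \nu^+(NK),\ \nu^+(-NK)\}.\]
\end{theorem}

Our construction is modeled on the description of HOMFLYPT homology by matrix factorizations due to Oblomkov and Rozansky \cite{OR16,OR20}; see also \cite{GNR}. Four ideas come from their work: the proof of Markov invariance through projective bundles \cite{OR16}, the identification of Jucys--Murphy braids with line bundles \cite{OR17}, the Koszul form of the Coxeter braid \cite{ORcox}, and the differential attached to a polynomial in $x,y$, which \cite{OR22} uses for $x^my^k$. We prove the versions that we need. The braid relations are quoted from Bezrukavnikov and Riche \cite{BR}.

Measuring a class that generates a localized homology goes back to \cite{OS03,Ra}, and Kronheimer and Mrowka \cite{KM19} do this with general valuations in instanton homology. Analogues of $\Upsilon$ were extracted from $\mathfrak{sl}_N$ homology by Lewark and Lobb \cite{LL} and from Khovanov homology by Ballinger \cite{Ba}. Popovi\'c \cite{Po} recently derived different invariants from HOMFLYPT homology and conjectured their concordance invariance. Knot Floer counterparts of corollary~\ref{cor:mult}(2) appear in \cite{BL,FK}.

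In section~\ref{sec:mf} we attach a complex to a braid and prove its invariance. Theorem~\ref{thm:main} is proved in sections~\ref{sec:conc} and~\ref{sec:cox}. The proof does not require functoriality under cobordisms. Section~\ref{sec:expl} contains the proofs of theorem~\ref{thm:ar} and corollary~\ref{cor:mult}, and section~\ref{sec:gap} the proof of theorem~\ref{thm:gap}. We do not prove equality in theorem~\ref{thm:main}(3), even for general torus knots; it is stated as a conjecture at the end.

\section{Matrix factorizations and knot invariants}\label{sec:mf}

\subsection{Matrix factorizations}

Our varieties are complex and quasi-projective, and they carry a $\CC^*$-action. Sheaves are equivariant and functors are derived. For an invariant function $\Phi$ on a smooth variety $M$, let $\MF(M,\Phi)$ be the $\ZZ/2$-graded derived category of coherent factorizations of $\Phi$. We use the standard formalism of \cite{EP,BFK}: pull-back, push-forward, tensor product, base change, the projection formula, and the functor $\iota^!=\iota^*\otimes\det N_\iota[\operatorname{codim}\iota]$ for a smooth closed subvariety.

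A coherent sheaf annihilated by $\Phi$ is an even object with zero differential. Short exact sequences of such sheaves give exact triangles, and $\cO_M/(\Phi)$ is the zero object. The \emph{support} of an object is the complement of the largest open set on which it vanishes. It lies in the critical locus of $\Phi$.

The complex $\RHom(\cF,\cG)$ has a parity and a $\ZZ$-grading by $\CC^*$-weights. We call the latter the \emph{degree} and denote its shift by $\langle1\rangle$. Unless a shift is displayed, isomorphisms are even and have degree zero. For an invariant function $x$ we write $\cF/x$ for the cone of $x\colon\cF\to\cF$.

\begin{lemma}\label{lem:clean}
Let $\iota\colon P\to M$ and $\Gamma\subset M$ be smooth closed subvarieties whose scheme-theoretic intersection $D$ is smooth, of codimension $r$ in $\Gamma$. Suppose $\Phi|_\Gamma=0$, let $\cM$ be a line bundle on $\Gamma$, and put $\cE=N_{P/M}|_D/N_{D/\Gamma}$. Then $\iota^!\cM$ has a finite filtration with successive cones
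\[\cM|_D\otimes\det N_{D/\Gamma}\otimes\textstyle\bigwedge^j\cE\,[r+j],\qquad j=0,\dots,\operatorname{rk}\cE,\]
in which the term $j=0$ is the first subobject.
\end{lemma}

\begin{proof}
The displayed sheaves are the sheaves $\mathcal{E}xt_M^{r+j}(\cO_P,\cM)$, and all other $\mathcal{E}xt$ sheaves vanish \cite[Appendix]{CKS}. Regard $\cM$ as a dg module over the Koszul algebra $\cO_M[\epsilon]$, $d\epsilon=\Phi$. Resolve it by a dg module $\cG$ that is a bounded complex of vector bundles. Then $(\cG,d+\epsilon)$ represents $\cM$. Since $\epsilon$ lowers the cohomological degree, it preserves the canonical truncations $\tau^{\le k}$ of the complex $(\iota^!\cG,d)$. Each quotient $\tau^{\le k}/\tau^{\le k-1}$ maps onto the $k$-th cohomology sheaf with contractible kernel.
\end{proof}

\subsection{The space and the potential}

Let $\Lambda=\CC[c_{ab}:1\le a+b\le\deg W]$, with every $c_{ab}$ of degree one. The coefficients of $W$ define a homomorphism $\Lambda\to A$. Put
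\[\bW(X,Y)=\sum c_{ab}X^aY^b,\qquad c=c_{10},\qquad \bW(x,0)=xQ(x).\]
Note that $Q(0)=c$ and that the image of $c$ in $A$ has valuation $\kappa$.

Flags in $V=\CC^n$ are complete and decreasing, $V=F^0\supset\dots\supset F^n=0$. Let
\[\tg=\{(X,F):XF^j\subset F^j\},\qquad \tN=\{(Y,F'):YF'^{\,j-1}\subset F'^{\,j}\}.\]
We write $\cL_j=F^{j-1}/F^j$ and $\cL'_j=F'^{\,j-1}/F'^{\,j}$, and we let $x_j=x_j(F)$ be the eigenvalue of $X$ on $\cL_j$. Define
\[\cX_n=\bigl\{(X,F,Y,F',v,u)\in\tg\times\tN\times V\times V^*:\CC\langle X,Y\rangle v=V\bigr\}/\mathrm{GL}_n\ \times\ \Spec\Lambda,\]
\[\Phi=\Tr(XY)+u\bigl(\bW(X,Y)v\bigr).\]
The action of $\mathrm{GL}_n$ is free, so $\cX_n$ is smooth. The group $\CC^*$ scales $u$ and the $c_{ab}$ with opposite weights. We put $\MF_n=\MF(\cX_n,\Phi)$.

The potential vanishes on $\Delta_n=\{F=F',\ u=0\}$, and we set $\one=\one_n=\cO_{\Delta_n}\in\MF_n$. The variety $\Delta_n$ is the product of $\Spec\Lambda$ with the free nested Hilbert scheme of \cite{OR16}.

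Let $\Sigma$ be the set of critical points of $\Phi$ with $u=0$. Differentiating $\Phi$ in $X$, $Y$, $u$, and along the rotations of $(Y,F')$, we find
\begin{equation}\label{eq:Sigma}
\Sigma=\{u=0,\ [X,Y]=0,\ \bW(X,Y)=0,\ X\text{ and }Y\text{ preserve }F\text{ and }F'\}.
\end{equation}

\subsection{Generators of the braid group}

Let $Z_i$ be the variety of triples $(X,F,G)$ such that $(X,F)\in\tg$ and
\[G^j=F^j\ \text{ for }j\ne i,\qquad (X-x_{i+1}(F))F^{i-1}\subset G^i.\]
It is a smooth subvariety of $\tg\times_{\mathfrak{gl}_n}\tg$, symmetric in $F$ and $G$. The eigenvalues of $X$ on the two flags differ by the transposition $s_i$. Let $E_i\subset Z_i$ be the divisor where $X$ is scalar on $F^{i-1}/F^{i+1}$. It is the zero locus of $X-x_{i+1}(G)\colon\cL_i(G)\to\cL_{i+1}(F)$, so
\begin{equation}\label{eq:E}
\cO(E_i)=\cL_{i+1}(F)\otimes\cL_i(G)^{-1}.
\end{equation}
Let $Z_i'=Z_i\cap(\tN\times\tg)\subset\tN\times\tN$.

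\begin{theorem}[{\cite[\S\S1.3, 1.5, 4, 5]{BR}}]\label{thm:BR}
Under convolution of equivariant complexes on the derived fiber products over $\mathfrak{gl}_n$, the kernels $\cO_{Z_i}$ satisfy the braid relations, the inverse of $\cO_{Z_i}$ is $\cO_{Z_i}(E_i)$, and the kernels $\cO_{Z_i'}$ are invertible.
\end{theorem}

The potential does not involve the flags, so these kernels act on $\MF_n$. Let $\cT_i$ be the functor with kernel $\cO_{Z_i}(E_i)[1]$ acting on the factor $\tg$. Its inverse has kernel $\cO_{Z_i}[1]$. Every $\beta\in\Br_n$ thus gives an autoequivalence $\cT_\beta$, defined up to isomorphism. If $w_\beta$ is the permutation of $\beta$, the projection formula gives
\begin{equation}\label{eq:slide}
\cT_\beta(\cF/x_j)\cong(\cT_\beta\cF)/x_{w_\beta(j)}.
\end{equation}
All functors in this subsection are linear over the space of the variables $(X,Y,v,u,c_{ab})$. In particular they commute with restriction to open sets defined by these variables.

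\begin{lemma}\label{lem:two}
\begin{enumerate}
\item There is an autoequivalence $\cR_i$ of $\MF_n$ that commutes with all $\cT_j$ and all operations $\cF\mapsto\cF/x_j$, and satisfies $\cR_i^{\pm1}\one\cong\cT_i^{\pm1}\one$.
\item There is a morphism $\chi_i\colon\one\to\cT_i\one$ that is an isomorphism over the open set where $Y$ is regular.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S\subset\cX_n$ be the smooth subvariety where $u=0$ and $F^j=F'^{\,j}$ for $j\ne i$. On $S$ the two flags give lines $\ell,\ell'$ in the plane $\Pi=F^{i-1}/F^{i+1}$. The identity, $Y$ and $X-x_{i+1}$ induce maps
\[f_1\colon\ell'\to \Pi/\ell,\qquad f_2\colon \Pi/\ell'\to\ell',\qquad f_3\colon \Pi/\ell\to \Pi/\ell',\]
and $\Phi|_S=f_1f_2f_3$. Let $\mathcal J$ be the functor with kernel $\cO_{Z_i'}$ acting on the factor $\tN$. By the definitions,
\begin{equation}\label{eq:elem}
\one=\cO_S/(f_1),\qquad\cT_i^{-1}\one=\cO_S/(f_3)[1],\qquad\mathcal J\one=\cO_S/(f_1f_2).
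\end{equation}

The kernel of $\cO_S/(\Phi)\to\cO_S/(f_1f_2)$ is $\cO_S/(f_3)\otimes\cL_i'\otimes\cL_i^{-1}$. Hence $\mathcal J\one\cong\cT_i^{-1}\one\otimes\cL'_i\otimes\cL_i^{-1}$. The twist by $\cL_i$ commutes with $\mathcal J$, and $\one\otimes\cL_i=\one\otimes\cL_i'$. So the autoequivalence
\[\cR_i^{-1}\cF=\mathcal J(\cF\otimes\cL_i')\otimes(\cL_i')^{-1}\]
sends $\one$ to $\cT_i^{-1}\one$. It acts only on the factor $\tN$, which gives the commutation properties. Applying $\cR_i\cT_i$ to $\cR_i^{-1}\one\cong\cT_i^{-1}\one$ gives $\cT_i\one\cong\cR_i\one$.

For (2), the exact sequence $0\to\one\to\cO_S/(f_1f_3)\to\cO_S/(f_3)\to0$ gives a morphism $\cT_i^{-1}\one\to\one$. Where $Y$ is regular, $f_2$ is invertible and the middle term is $\cO_S/(\Phi)\cong0$. Now apply $\cT_i$.
\end{proof}

\subsection{The complex of a braid}

Let $e\colon\Delta_n\to\cX_n$ be the embedding. Define
\[\cC_\beta=\cT_\beta\one,\qquad\bS_\beta=e^!\cC_\beta,\qquad\HH(\beta)=\RHom(\one,\cC_\beta)=\mathrm R\Gamma(\Delta_n,\bS_\beta).\]
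The version with a base point on the $j$-th strand is $\HH_j(\beta)=\RHom(\one,\cC_\beta/x_j)$.

\begin{proposition}\label{prop:basic}
Let $\alpha,\beta\in\Br_n$.
\begin{enumerate}
\item The object $\cC_\beta$ is supported on $\Sigma$, and $x_j=x_{w_\beta(j)}$ on the support of $\bS_\beta$.
\item $\HH_j(\beta)\cong\HH_{w_\alpha(j)}(\alpha\beta\alpha^{-1})$.
\item $\cC_{\FT_m\beta}\cong\cC_\beta\otimes\det(V/F^m)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By induction on the length of a word for $\beta$, the object $\cC_\beta$ is supported where $u=0$, $X$ preserves $F'$, and $x_{w_\beta(j)}(F)=x_j(F')$. Its support consists of critical points. This proves (1).

By lemma~\ref{lem:two}, $\cC_{\beta\sigma_i}/x_j\cong\cR_i(\cC_\beta/x_j)$. Therefore
\[\HH_j(\beta\sigma_i)\cong\RHom(\cR_i^{-1}\one,\cC_\beta/x_j)\cong\RHom(\cT_i^{-1}\one,\cC_\beta/x_j)\cong\HH_{s_i(j)}(\sigma_i\beta),\]
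which implies (2).

Let $\theta_j$ be the twist by $\cL_j$. Formula \eqref{eq:E} says that $\cT_i\cong\theta_{i+1}\cT_i^{-1}\theta_i^{-1}$, that is, $\theta_{i+1}\cong\cT_i\theta_i\cT_i$. On $\Sigma$ the subspace $F^1$ is invariant under $X$ and $Y$, so it does not contain $v$. Thus $v$ trivializes $\cL_1$ near $\Sigma$. On objects supported on $\Sigma$ we conclude that $\theta_j$ acts as the braid $\delta_j=\sigma_{j-1}\cdots\sigma_1^2\cdots\sigma_{j-1}$. Since $\FT_m=\delta_2\cdots\delta_m$, (3) follows.
\end{proof}

\subsection{Induction functor and Markov moves}

Let $\iota\colon P\to\cX_{n+1}$ be the smooth subvariety where the lines $F^n$ and $F'^{\,n}$ coincide and $u$ vanishes on this line $L$. Passing to $\bar V=V/L$ gives a map $p\colon P\to\cX_n$ with $p^*\Phi=\iota^*\Phi$.

We claim that $(p,x_{n+1})\colon P\to\cX_n\times\mathbb A^1$ is a $\PP^n$-bundle with $L=\cO(1)$. Since $\bar v$ is cyclic, the map
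\[(\bar X-x_{n+1},\bar Y,\bar v)\colon\bar V\oplus\bar V\oplus\cO\to\bar V\]
is onto. Its kernel $\cK$ has rank $n+1$ and $\det\cK=\det\bar V$. A point of $P$ gives a surjection $(X-x_{n+1},Y,v)\colon\bar V\oplus\bar V\oplus\cO\to V$, and hence a surjection $\cK\to L$. Conversely, a surjection $\cK\to L$ recovers $V$ as a quotient of $\bar V\oplus\bar V\oplus\cO$, together with $X$, $Y$ and $v$. This proves the claim.

In particular $\Delta_{n+1}=p^{-1}(\Delta_n)$ is a $\PP^n$-bundle over $\Delta_n\times\mathbb A^1$. So $\Delta_n$ is projective over $\Lambda[x_1,\dots,x_n]$, and the homology of $\HH(\beta)$ is finitely generated over this ring.

Put $\Ind=\iota_*p^*\colon\MF_n\to\MF_{n+1}$. Then $\Ind\one_n=\one_{n+1}$. For $i<n$ the correspondence $Z_i$ does not move $F^n$, and its restriction to $P$ is pulled back from $\cX_n$. By base change, $\Ind$ commutes with $\cT_\beta$ for $\beta\in\Br_n$.

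\begin{proposition}\label{prop:markov}
For $\beta\in\Br_n$ and $j\le n$ there are isomorphisms commuting with $x_1,\dots,x_n$,
\[\HH_j(\beta\sigma_n)\cong\HH_j(\beta),\qquad\HH_j(\beta\sigma_n^{-1})\cong\HH_j(\beta)\langle\pm1\rangle .\]
The same holds for $\HH$.
\end{proposition}

\begin{proof}
Take $\cF=\cT_\beta^{-1}(\one_n/x_j)[1]$, or $\cF=\cT_\beta^{-1}\one_n$ in the case of $\HH$. The left-hand sides are
\[\RHom(\Ind\cF,\cT_n^{\pm1}\one)=\RHom(\cF,p_*\iota^!\cT_n^{\pm1}\one).\]
So it suffices to identify $p_*\iota^!\cT_n^{\pm1}\one$ with $\one_n$ up to the stated shifts.

Let $\Gamma=\{f_3=0\}\subset S$ be as in \eqref{eq:elem}, for $i=n$. Then $\cT_n^{-1}\one=\cO_\Gamma[1]$ and $\cT_n\one=\cO_\Gamma(E_n)[1]$. The intersection $D=\Gamma\cap P$ is the smooth variety $\Delta_{n+1}\cap\{x_n=x_{n+1}\}$. It is a divisor in $\Gamma$ and a $\PP^n$-bundle over $\Delta_n$. On $D$ we have
\[N_{P/\cX_{n+1}}=\bigl(\bar V\oplus\cO\langle\pm1\rangle\bigr)\otimes L^{-1},\qquad N_{D/\Gamma}=\cL_n\otimes L^{-1}=\cO(-E_n)|_D.\]
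The shifted summand comes from the equation $u|_L=0$. Hence
\[\cE=\bigl(V/F^{n-1}\oplus\cO\langle\pm1\rangle\bigr)\otimes\cO(-1)\]
has rank $n$, and its first factor is pulled back from $\Delta_n$.

By lemma~\ref{lem:clean}, $\iota^!\cT_n\one$ is filtered by the objects $\bigwedge^k\cE[k]$, $0\le k\le n$. They have degree $-k$ on the fibers $\PP^n$, so only $k=0$ survives the push-forward. It gives $\one_n$.

The object $\iota^!\cT_n^{-1}\one$ is filtered by $\cL_n\otimes\cO(-1)\otimes\bigwedge^k\cE[k]$. Now only $k=n$ survives. It gives $\one_n\otimes\det\bar V\otimes\det\cK^{-1}\langle\pm1\rangle=\one_n\langle\pm1\rangle$.
\end{proof}

\section{Concordance homomorphisms}\label{sec:conc}

\subsection{The canonical generator}

Let $\Theta=\det Q(X)=\prod_jQ(x_j)$, and let $\cX_n^\circ=\{\Theta\ne0\}$. Put $\Lambda^\circ=\Lambda[c^{-1}]$.

At a point of $\Sigma$ the eigenvalues of $X$ are roots of $xQ(x)$, by \eqref{eq:Sigma}. So on $\Sigma\cap\cX_n^\circ$ the matrix $X$ is nilpotent and $c\neq0$. Then $V$ is a cyclic module over $\CC[[x,y]]/(\bW)=\CC[[y]]$. Hence $Y$ is regular and $F=F'$ is its unique invariant flag. Thus $\Sigma\cap\cX_n^\circ$ is the image of a section
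\[\gamma^\circ\colon\Spec\Lambda^\circ\to\Delta_n.\]

\begin{lemma}\label{lem:gen}
Over $\cX_n^\circ$ there is an isomorphism $g_\beta\colon\one\to\cC_\beta$, unique up to $\CC^*$, and
\[\HH(\beta)[\Theta^{-1}]\cong\Lambda^\circ\cdot g_\beta.\]
A function defined near the image of $\gamma^\circ$ acts on this module through its restriction to $\gamma^\circ$.
\end{lemma}

\begin{proof}
By lemma~\ref{lem:two}(2), each $\chi_i$ is an isomorphism over $\cX_n^\circ$. Their composites give $g_\beta$. Hence $\HH(\beta)[\Theta^{-1}]$ is the endomorphism complex of $\one$ over $\cX_n^\circ$, for every $\beta$.

We compute it with $\beta=\cox$. For $n=1$ the potential is $u\,x_1Q(x_1)$, so proposition~\ref{prop:markov} gives $\HH(\cox)\cong\Lambda[x_1]/(x_1Q(x_1))$. The differences $x_j-x_1$ act nilpotently by proposition~\ref{prop:basic}(1). So inverting $\Theta$ amounts to inverting $Q(x_1)$, and the result is $\Lambda^\circ$. A unital $\Lambda^\circ$-algebra that is free of rank one is $\Lambda^\circ$ itself. Its units of degree zero are the constants, which proves uniqueness.

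A function vanishing on $\gamma^\circ$ acts on $\Lambda^\circ$ by a nilpotent element, hence by zero.
\end{proof}

In particular each $x_j$ acts by zero. So the even homology of $\HH_j(\beta)[\Theta^{-1}]$ is also freely generated by $g_\beta$. Localization at $\Theta$ and $t$ gives a map
\[\varepsilon\colon H^{\mathrm{even}}\bigl(\HH_j(\beta)\otimes_\Lambda A\bigr)\to\KK\cdot g_\beta=\KK .\]
Its source is finitely generated over $A[x_1,\dots,x_n]$, and the $x_i$ act by zero on its target. So its image is a nonzero fractional ideal. We define $\mu_j(\beta)\in\ZZ$ by
\[\operatorname{im}\varepsilon=t^{\mu_j(\beta)}A.\]
The homogeneous generators of $\Lambda^\circ g_\beta$ are the constant multiples of the elements $c^kg_\beta$. Hence an isomorphism that is compatible with localization and shifts the degree by $k$ changes $\mu_j$ by $\pm k\kappa$.

\subsection{An invariant of pointed links}

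\begin{proposition}\label{prop:mu}
Let $\alpha,\beta\in\Br_n$ and $j\le n$. Let $\beta\sqcup1$ be the image of $\beta$ in $\Br_{n+1}$.
\begin{enumerate}
\item $\mu_j(\beta)=\mu_{w_\alpha(j)}(\alpha\beta\alpha^{-1})$.
\item $\mu_j(\beta\sigma_i)\le\mu_j(\beta)$ for $i<n$.
\item $\mu_j(\beta\sqcup1)\le\mu_j(\beta)$.
\item $\mu_j(\beta\sigma_n)=\mu_j(\beta)$ and $\mu_j(\beta\sigma_n^{-1})=\mu_j(\beta)+\kappa$.
\item $\mu_{w_\alpha(j)}(\alpha\beta)\le\mu_{w_\alpha(j)}(\alpha)+\mu_j(\beta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The isomorphisms of proposition~\ref{prop:basic}(2) commute with $\Theta$, which gives (1). The morphism $\cT_\beta\chi_i$ takes $g_\beta$ to $g_{\beta\sigma_i}$, which gives (2). The functor $\Ind$ takes an isomorphism over $\cX_n^\circ$ to an isomorphism over $\cX_{n+1}^\circ$. So it takes $g_\beta$ to $g_{\beta\sqcup1}$, which gives (3).

On the homology of $\HH_j(\beta\sigma_n^{\pm1})$ the element $x_{n+1}-x_k$ is nilpotent for some $k\le n$. So the isomorphisms of proposition~\ref{prop:markov} are compatible with localization. They give $\mu_j(\beta\sigma_n)=\mu_j(\beta)$ and $\mu_j(\beta\sigma_n^{-1})=\mu_j(\beta)\pm\kappa$. By (2) the sign is positive.

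For (5) we extend all morphism complexes from $\Lambda$ to $A$. Take even classes
\[\eta\colon\one\to\cC_\alpha/x_{w_\alpha(j)}=\cT_\alpha(\one/x_j),\qquad\eta'\colon\one\to\cC_\beta/x_j.\]
Since $x_j$ is null-homotopic on $\cC_\beta/x_j$, the class $\eta'$ extends to $\tilde\eta'\colon\one/x_j\to\cC_\beta/x_j$. Put $\eta''=\cT_\alpha(\tilde\eta')\circ\eta$. After localization, $\eta$ is $\varepsilon(\eta)g_\alpha$ followed by $\cT_\alpha$ of the canonical map $\one\to\one/x_j$. So $\eta''$ localizes to $\varepsilon(\eta)\,\cT_\alpha(\eta')\circ g_\alpha$. As $\cT_\alpha(g_\beta)\circ g_\alpha=g_{\alpha\beta}$, we get $\varepsilon(\eta'')=\varepsilon(\eta)\varepsilon(\eta')$.
\end{proof}

Let $L$ be an oriented link with a marked component. Present it as the closure of $\beta\in\Br_n$, with the $j$-th strand on the marked component. Let $\operatorname{wr}(\beta)$ be the exponent sum, and set
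\begin{equation}\label{eq:tau}
\tau_W(L)=\mu_j(\beta)+\frac\kappa2\bigl(\operatorname{wr}(\beta)-n+1\bigr).
\end{equation}
By (1) with $\alpha=\beta$, the choice of $j$ does not matter. By (1), (4) and Markov's theorem, neither does the choice of $\beta$. For a knot $\tau_W$ is an integer, and for the unknot it is zero.

\begin{corollary}\label{cor:moves}
\begin{enumerate}
\item Adding a split unmarked unknot to $L$ decreases $\tau_W$ by at least $\kappa/2$.
\item An oriented band move away from a base point on the marked component changes $\tau_W$ by at most $\kappa/2$.
\item $\tau_W(K\#K')\le\tau_W(K)+\tau_W(K')$ for all knots $K,K'$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first statement is proposition~\ref{prop:mu}(3).

For the second, shrink the band into a small ball. We may arrange that $L$ meets the ball in two parallel, equally oriented arcs, and that the move inserts a positive crossing. Alexander's braiding procedure can be carried out away from this ball. The move then takes the form $\beta\mapsto\beta\sigma_i$, so $\tau_W$ increases by at most $\kappa/2$. The same applies to the inverse move.

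For the third, write $K\#K'$ as the closure of $\alpha\beta$. Here $\alpha$ is a braid for $K$ on the strands $1,\dots,n$, and $\beta$ is a braid for $K'$ on the strands $n,\dots,n+n'-1$. Apply proposition~\ref{prop:mu}(5) with $j=n$, and then remove the trivial strands using (1) and (3).
\end{proof}

\subsection{Mirror image}

\begin{proposition}\label{prop:mirror}
For every knot $K$ we have $\tau_W(-K)=-\tau_W(K)$.
\end{proposition}

\begin{proof}
Let $K$ be the closure of $\beta\in\Br_n$, so that $-K$ is the closure of $\beta^{-1}$. By proposition~\ref{prop:basic}(1), $\bS_\beta/x_1$ is supported on $x_1=\dots=x_n=0$. This locus is projective over $\Lambda$, and on it $\Theta=c^n$. So $\HH_1(\beta)$ is a perfect complex over $\Lambda$, and localizing it at $\Theta$ amounts to inverting $c$. The odd homology of the localization is also free of rank one. Using its generator of degree zero, define $\mu^{\mathrm{odd}}(\beta)$ in the same way as $\mu_1(\beta)$.

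We first show that
\begin{equation}\label{eq:odd}
\mu^{\mathrm{odd}}(\beta)=\mu_1(\beta)+\kappa.
\end{equation}
The object $\one$ is the tensor product of a factorization of $\Tr(XY)$ with the Koszul factorization $\bigwedge^\bullet V$. The differential of the latter is contraction with $u$ plus multiplication by $\bW(X,Y)v$. This factor does not involve the flags, so $\cC_\beta$ has the same form. On $\Delta_n\cap\{x_1=0\}$ we have $u=0$, $\bW(X,Y)v\in F^1$ and $V=F^1\oplus\cO v$. There the Koszul complex is the tensor product of a complex $\bigwedge^\bullet F^1$ and the exterior algebra on $v$ with zero differential. Hence
\[\HH_1(\beta)\cong\overline{\HH}\oplus\overline{\HH}[1]\langle\pm1\rangle\]
for some complex $\overline{\HH}$, and so $\mu^{\mathrm{odd}}=\mu_1\pm\kappa$. The composite $\HH_1(\beta)\to\HH(\beta)[1]\to\HH_1(\beta)[1]$ takes the odd generator to the even one. Thus $\mu_1\le\mu^{\mathrm{odd}}$, and \eqref{eq:odd} follows.

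The varieties $\tg$, $\tN$ and $V\times V^*$ have invariant volume forms. So the canonical bundle of $\cX_n$ over $\Lambda$ is trivial, up to a degree shift that depends only on $n$. The relative dimension $n^2+n$ is even. Grothendieck duality, \eqref{eq:slide} and proposition~\ref{prop:basic}(2) give, up to this shift,
\[\RHom_\Lambda(\HH_1(\beta),\Lambda)\cong\RHom(\cC_\beta/x_1,\one)\cong\RHom(\cC_\beta,\one/x_1)[1]\cong\HH_1(\beta^{-1})[1].\]
Over the discrete valuation ring $A$, dual complexes have dual homology modulo torsion. The two generators of degree zero pair to a constant multiple of $c^k$, where $k$ depends only on $n$. Therefore $\mu_1(\beta)+\mu^{\mathrm{odd}}(\beta^{-1})=-k\kappa$.

By \eqref{eq:odd} and \eqref{eq:tau}, the sum $\tau_W(K)+\tau_W(-K)$ is the same for all knots that are closures of $n$-strand braids. The unknot is such a knot, so the sum is zero.
\end{proof}

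\subsection{Proof of theorem~\ref{thm:main}(1)}

Corollary~\ref{cor:moves}(3), applied to $K,K'$ and to $-K,-K'$, shows with proposition~\ref{prop:mirror} that $\tau_W$ is additive.

Suppose that $K_0$ and $K_1$ are joined by a connected oriented cobordism of genus $g$. By the normal form theorem \cite[Proposition 2.6.11]{OSSbook} there are knots $K_0',K_1'$ with the following properties. Each $K_i'$ arises from $K_i$ by adding some number of split unknots and performing the same number of oriented band moves. The knots $K'_0$ and $K_1'$ differ by $2g$ oriented band moves.

Corollary~\ref{cor:moves} gives $\tau_W(K_i')\le\tau_W(K_i)$. It also gives $\tau_W(-K_i')\le\tau_W(-K_i)$, so $\tau_W(K_i')=\tau_W(K_i)$. Finally $|\tau_W(K_0')-\tau_W(K_1')|\le\kappa g$. This proves concordance invariance and the genus bound. \qed

\section{Coxeter matrix factorization}\label{sec:cox}

The lattice $V_n\subset\KK[y]/(y^n)$ carries the operators $x,y$, the cyclic vector $1$ and the flag $F^m=V_n\cap(y^m)$. These data define an arc
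\[\gamma\colon\Spec A\to\Delta_n\]
over $\Spec A\to\Spec\Lambda$. Its generic point lies on $\gamma^\circ$, all $x_j$ vanish on it, and $\gamma^*(V/F^m)=V_m$.

The section $\psi_m=v\wedge Yv\wedge\dots\wedge Y^{m-1}v$ of $\det(V/F^m)$ is invertible along $\gamma^\circ$, and $\gamma^*\psi_m$ vanishes to order $h_W(m)$. By proposition~\ref{prop:basic}(3) and the uniqueness in lemma~\ref{lem:gen},
\begin{equation}\label{eq:twistgen}
g_{\FT_m\beta}=g_\beta\otimes\psi_m .
\end{equation}

\subsection{Full twists}

\begin{proposition}\label{prop:twist}
For every $\beta\in\Br_n$ and $m\le n$ we have $\mu_j(\FT_m\beta)\le\mu_j(\beta)-h_W(m)$.
\end{proposition}

\begin{proof}
By Nakayama's lemma some monomials $x^{a_1}y^{b_1},\dots,x^{a_m}y^{b_m}$ form a basis of $V_m$. The section $\psi=\bigwedge_kX^{a_k}Y^{b_k}v$ then generates $\gamma^*\det(V/F^m)$. By \eqref{eq:twistgen} and the last statement of lemma~\ref{lem:gen},
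\[\varepsilon(\eta\otimes\psi)=\varepsilon(\eta)\cdot\gamma^*(\psi/\psi_m)\]
for every class $\eta$. The last factor has valuation $-h_W(m)$.
\end{proof}

\subsection{Restriction to the arc}

For the opposite inequality we restrict classes to $\gamma$. The first half of the next proof is a coordinate-free form of the description of the Coxeter braid in \cite{ORcox}.

\begin{proposition}\label{prop:prim}
The homology of $\gamma^*\bS_{\cox}$ is a free $A$-module. There is a class $\eta_0$ in the homology of $\HH(\cox)$ that localizes to $g_{\cox}$ and such that $\gamma^*\eta_0$ is part of a basis of this module.
\end{proposition}

\begin{proof}
Let $B\to\Delta_n$ be the tower of $\PP^1$-bundles that parametrizes chains of flags $F'=G_n,G_{n-1},\dots,G_1$, where $G_i$ and $G_{i+1}$ agree except at the $i$-th subspace. We embed $\Delta_n$ in $B$ as the constant chains. Let $\Gamma\subset B$ be the derived locus where $(X,G_i,G_{i+1})\in Z_i$ for all $i$. Each $i$ imposes one equation.

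Setting $F=G_1$ maps $\Gamma$ to $\cX_n$. This map is a closed embedding, because $G_i^j=F^j$ for $j\ge i$ and $G_i^j=F'^{\,j}$ for $j<i$. By base change,
\[\cC_{\cox}=\cM[n-1],\qquad\cM=\cO_\Gamma(E_1+\dots+E_{n-1}).\]

On $\Delta_n\subset B$ the equations of $\Gamma$ become $x_i=x_{i+1}$. Hence along
\[D=\Gamma\cap\Delta_n=\{x_1=\dots=x_n\}\subset\Delta_n\]
the locus $\Gamma$ is a smooth variety, transverse to $\Delta_n$ in $B$. So $N_{D/\Gamma}$ is filtered by the line bundles $\Hom(\cL_{i+1},\cL_i)$, and $\cM|_D\otimes\det N_{D/\Gamma}$ is trivial by \eqref{eq:E}.

Let $d$ be the codimension of $\Delta_n$ in $\cX_n$. By lemma~\ref{lem:clean}, $\bS_{\cox}$ is filtered by the objects $\bigwedge^k\cE[k]$, where $\cE$ is a bundle of rank $d-n+1$ on $D$. Let $\eta_0$ be the composite $\cO_{\Delta_n}\to\cO_D\to\bS_{\cox}$. It is even and has degree zero.

The $n-1$ equations of $D$ vanish on $\gamma$. So $\gamma^*\cO_D$ is a Koszul complex with zero differential, of rank $2^{n-1}$, and $1$ is one of its basis vectors. Thus $\gamma^*\bS_{\cox}$ is an iterated extension of free modules of total rank $2^{n-1}\cdot2^{d-n+1}=2^d$. The same holds for the fiber of $\bS_{\cox}$ at any point of $\gamma^\circ$.

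At such a point we can also compute the homology of the fiber directly, since $\cC_{\cox}\cong\one$ there. Choose local equations $z_1,\dots,z_d$ of $\Delta_n$ and write $\Phi=\sum z_k\Phi_k$. Locally $\one$ is the Koszul factorization with entries $z_k,\Phi_k$. All these entries vanish at a critical point on $\Delta_n$. So the homology of the fiber has dimension exactly $2^d$.

It follows that all connecting maps of the filtration vanish at every point of $\gamma^\circ$, including the generic point of $\gamma$. By induction along the filtration, the connecting maps over $A$ are maps of free modules that vanish over $\KK$, so they vanish. Hence the homology of $\gamma^*\bS_{\cox}$ is free and $\gamma^*\eta_0$ is part of a basis.

The same argument shows that $\eta_0$ is nonzero at every point of $\gamma^\circ$. So it localizes to $g_{\cox}$ times a unit of $\Lambda^\circ$ of degree zero, that is, a constant.
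\end{proof}

\subsection{Proof of theorem~\ref{thm:main}(2) and (3)}

Let $\beta=\FT_{m_1}\cdots\FT_{m_l}\cdot\cox$. Since $\mu_1(\cox)=0$, proposition~\ref{prop:twist} gives $\mu_1(\beta)\le-\sum h_W(m_i)$.

Since $x_1$ vanishes on $\gamma$, restriction to $\gamma$ defines a map
\[\HH_1(\beta)\otimes_\Lambda A\to\gamma^*\bS_\beta=\gamma^*\bS_{\cox}\otimes\bigotimes_i\det V_{m_i}.\]
It is compatible with localization, because $\gamma^*\Theta\neq0$. By \eqref{eq:twistgen} it sends an even class $\eta$ to
\[\varepsilon(\eta)\cdot\gamma^*\eta_0\otimes\bigotimes_i\gamma^*\psi_{m_i}.\]
By proposition~\ref{prop:prim}, this element is integral only if $\val\varepsilon(\eta)+\sum h_W(m_i)\ge0$. Hence $\mu_1(\beta)=-\sum h_W(m_i)$, and \eqref{eq:tau} gives (2).

For (3), take a branch of multiplicity $m$ and choose coordinates in which it is tangent to the $x$-axis. Its link is the closure of the $m$-strand braid traced by $y$ over a small circle $|x|=\mathrm{const}$. The strict transform has coordinates $(x,y/x)$. So this braid is $\FT_m\beta'$, where the closure of $\beta'$ is the link of the strict transform. By proposition~\ref{prop:twist}, passing from $\beta'$ to $\FT_m\beta'$ increases $\tau_W$ by at most $\kappa\binom m2-h_W(m)$. Induction on the number of blow-ups proves (3). \qed

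\section{Explicit computations}\label{sec:expl}

\subsection{Branches of plane curves}

Let $(x(t),y(t))$ parametrize a branch of a curve $W_0=0$ at the origin, where $W_0\in\CC[x,y]$ and $\partial_xW_0(x(t),y(t))\neq0$. Let $0=s_0<s_1<\cdots$ be the semigroup of the branch, that is, the set of valuations of nonzero elements of $R=\CC[x(t),y(t)]$.

\begin{proposition}\label{prop:branch}
For $W=W_0(x+x(t),y+y(t))$ we have
\[\kappa=\val\partial_xW_0(x(t),y(t)),\qquad h_W(m)=\binom m2\val y(t)-\sum_{j<m}s_j.\]
\end{proposition}

\begin{proof}
The formula for $\kappa$ is the definition. The substitution $x=x(tz)-x(t)$, $y=y(tz)-y(t)$ solves $W=0$ and identifies $\KK[[y]]$ with $\KK[[z-1]]$. The lattice $V_m$ is spanned by the series $\varphi(tz)$, $\varphi\in R$. We compute determinants in the basis $(z-1)^i$, $i<m$.

If $\varphi=t^s+\cdots$, the coefficient of $(z-1)^i$ in $\varphi(tz)$ is $\binom sit^s$ plus higher terms. By the Vandermonde formula, the determinant of $m$ such series with distinct values of $s$ has valuation $\sum s$. Every $m$-dimensional subspace of $R$ has a basis with distinct valuations. So $\det V_m$ has valuation $\sum_{j<m}s_j$. The determinant of $1,y,\dots,y^{m-1}$ is $(ty'(t))^{\binom m2}$.
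\end{proof}

For example, let $p,q$ be coprime. The curve $x^p=y^q$ gives a homomorphism bounded by $(p-1)q\,g_4$. Its value on $T_{n,n+1}$ is $(pq-p-q)\binom n2$ plus the sum of the $n$ smallest elements of the semigroup $\langle p,q\rangle$.

\subsection{Proof of theorem~\ref{thm:ar}}

The difference $d_j=h_W(j+1)-h_W(j)$ has the following meaning. Consider the elements of $A[\xi(y),y]$ that are divisible by $y^j$ in $\KK[[y]]$. Their coefficients of $y^j$ form the fractional ideal $t^{-d_j}A$.

Replacing $W(x,y)$ by $W(x,y^a)$ does not change $\kappa$. It replaces the ring above by $\bigoplus_{i<a}y^iA[\xi(y^a),y^a]$, and so it replaces $d_j$ by $d_{\lfloor j/a\rfloor}$.

Take $W_0=x^2-y^{2r-1}$ with the parametrization $(t^{2r-1},t^2)$. Then $\kappa=2r-1$ and $s_j=\min(2j,j+r-1)$, so $d_j=(j-r+1)_+$. After the substitution $y\mapsto y^a$ we get $d_j=\#\{k\ge r:ka\le j\}$. Summing over $j<m$ gives $h_W(m)=\sum_{k\ge r}(m-ka)_+$. Now apply theorem~\ref{thm:main}. \qed

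\subsection{Proof of corollary~\ref{cor:mult}}

For $W=tx$ we have $\kappa=1$ and $h_W=0$. The homomorphism $\tau_{a,2}-\tau_{a,1}-2\tau_{tx}$ takes the value $\sum(m_i-a)_+$ on $K(\vec m)$, and it is bounded by $(3+1+2)g_4$. This proves (1). For (2), combine the three relations
\[\tau_W(K')-\tau_W(K)\le\kappa\bigl(g(K')-g(K)\bigr),\]
\[\tau_W(K')=\kappa g(K')-\sum h_W(m_j'),\qquad\tau_W(K)\le\kappa g(K)-\sum h_W(m_i).\]
\qed

\section{Comparison with earlier bounds}\label{sec:gap}

\subsection{Upsilon and signatures}

To a combination $K=\sum a_nT_{n,n+1}$ we attach the function
\[G_K(z)=\sum_na_n(n-z)_+.\]
For a function $G$ on $(0,\infty)$ with bounded support put $U_G(s)=\sum_{k\ge1}G(ks)$. The formula for $\Upsilon_{T_{n,n+1}}$ in \cite[Proposition 6.3]{OSS17} can be written as
\begin{equation}\label{eq:ups}
-\frac s2\,\Upsilon_K\Bigl(\frac2s\Bigr)=\tau(K)-U_{G_K}(s)\quad(s\ge1),\qquad\tau(K)=\sum_n a_n\binom n2=U_{G_K}(1).
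\end{equation}
So $\Upsilon$ controls the sums of $G_K$ over multiples of $s$. Corollary~\ref{cor:mult} controls its individual values:
\begin{equation}\label{eq:new}
g_4(NK)\ge N\,|G_K(a)|/6\qquad\text{for all integers }a,N\ge1.
\end{equation}
The next lemma says that the sums do not bound the values.

\begin{lemma}\label{lem:unb}
For every $C$ there is a smooth, compactly supported function $G$ on $(0,\infty)$ with $\int G=0$ and $|G(1)|>C\sup|U_G|$.
\end{lemma}

\begin{proof}
For such $G$ the function $U_G$ is continuous and vanishes for large $s$. By Poisson summation it is $O(s)$ as $s\to0$. Comparison with the integral shows that $|U_G|$ is bounded by the total variation of $G$.

Suppose the lemma is false. By the Hahn--Banach and Riesz theorems there is a finite signed measure $\rho$ on $(0,\infty)$ with $G(1)=\int U_G\,d\rho$ for all such $G$. Fix a smooth, compactly supported $\varphi$ with $\varphi(0)=1$ and $\int\varphi=0$. For $z_0>0$ take $G(z)=\varphi((z-z_0)/\delta)$ and let $\delta\to0$. The functions $U_G$ converge boundedly to the indicator function of $I(z_0)=\{z_0/k:k\ge1\}$. Hence $\rho(I(1))=1$, and $\rho(I(z_0))=0$ for $z_0\ne1$.

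For a prime $p$, the set $I(p)$ is the disjoint union of $I(1)$ and $\{p/k:p\nmid k\}$. So the latter set has measure $-1$. These sets are disjoint for distinct primes, which contradicts the finiteness of $\rho$.
\end{proof}

\begin{lemma}\label{lem:sig}
Let $f(z)=\{z\}(1-\{z\})$, where $\{z\}$ is the fractional part. For generic $\omega=e^{2\pi i\theta}$, $0<\theta<1$, we have, uniformly in $n$ and $\theta$,
\[-\tfrac12\sigma_\omega(T_{n,n+1})=n(n+1)\theta(1-\theta)+n\bigl(f(n\theta)-f((n+1)\theta)\bigr)+O(1).\]
\end{lemma}

\begin{proof}
Let $N(\theta)$ be the number of pairs $i,j\ge1$ with $\frac in+\frac j{n+1}<\theta$. The lattice point formula for signatures \cite{Lit} says that the left-hand side equals $\binom n2-N(\theta)-N(1-\theta)$.

Write $(n+1)\theta=l+\phi$ with $l\in\ZZ$ and $0<\phi<1$. The inequality defining $N(\theta)$ reads $i+j+\frac in<l+\phi$, so
\[N(\theta)=\tfrac12(l^2-3l)+\min(l,n\phi)+O(1).\]
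For $N(1-\theta)$ we replace $(l,\phi)$ by $(n-l,1-\phi)$. Hence the left-hand side is $l(n-l)+|l-n\phi|+O(1)$. Substituting $l=n\theta+\theta-\phi$ turns this into
\[n^2\theta(1-\theta)+n\bigl((\theta-\phi)(1-2\theta)+|\theta-\phi|\bigr)+O(1).\]
The coefficient of $n$ equals $\theta(1-\theta)+f(\phi-\theta)-f(\phi)$, because $f(z)=|z|-z^2$ for $|z|<1$.
\end{proof}

\subsection{The invariant $\nu^+$}

For large multiples of a knot, $\nu^+$ is controlled by $\Upsilon$. We do not know a reference for this, so we include a proof.

\begin{lemma}\label{lem:nu}
For every knot $K$ we have $\nu^+(NK)\le N\,b(K)+O(1)$ as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $(i,j)$ be the two filtrations of $\mathrm{CFK}^\infty$. For $\lambda\in[0,1]$ call $(1-\lambda)i+\lambda j$ the $\lambda$-level, and let $H_\lambda(m)$ be the half-plane where it is at most $\lambda m$. The least $\lambda$-level of a cycle that generates the homology in degree zero is $-\Upsilon_K(2\lambda)/2\le\lambda\, b(K)$ \cite{Li17}. For an integer $m\ge0$, we have $\nu^+\le m$ if such a cycle lies in $H_0(m)\cap H_1(m)$.

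Choose $0=\lambda_0<\dots<\lambda_k=1$ so that the order of the generators of each degree by $\lambda$-level is constant inside every interval. On the $l$-th interval, Gaussian elimination splits $\mathrm{CFK}^\infty(K)$ into the span of a generating cycle $z_l$ and acyclic two-term complexes. This splitting is filtered for all $\lambda\in[\lambda_{l-1},\lambda_l]$.

Let $\mathsf C=\mathrm{CFK}^\infty(K)^{\otimes N}$ and $m=\lceil Nb(K)\rceil$. The cycle $z_l^{\otimes N}$ lies in $H_{\lambda_{l-1}}(m)\cap H_{\lambda_l}(m)$. Every other summand of $\mathsf C$ is contracted by a homotopy that acts on a single tensor factor. Hence there is an integer $m_0\ge0$, independent of $N$, such that $z_l^{\otimes N}-z_{l+1}^{\otimes N}$ is a boundary within $H_l:=H_{\lambda_l}(m+m_0)$ for $0<l<k$.

For a lattice point, the set of $l$ such that it lies in $H_l$ is empty or is an interval containing $0$ or $k$. So the sequence of complexes
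\[0\to\mathsf C\{H_0\cap H_k\}\to\bigoplus_{l=1}^k\mathsf C\{H_{l-1}\cap H_l\}\to\bigoplus_{l=1}^{k-1}\mathsf C\{H_l\}\to0\]
is exact, where the last map takes consecutive differences. The class of $(z_l^{\otimes N})_l$ maps to zero. It therefore comes from a generating cycle in $H_0\cap H_k$, and $\nu^+(NK)\le m+m_0$.
\end{proof}

\subsection{Proof of theorem~\ref{thm:gap}}

We extend $\tau$, $\Upsilon$, $\sigma_\omega$ and $G_K$ linearly to combinations with real coefficients, and define $b$ by the same formula. By lemma~\ref{lem:unb} choose $G$ with $|G(1)|>6C\sup|U_G|$. For a large integer $a$ put
\[a_n=a\Bigl(G\bigl(\tfrac{n-1}a\bigr)-2G\bigl(\tfrac na\bigr)+G\bigl(\tfrac{n+1}a\bigr)\Bigr),\qquad K=\sum_na_nT_{n,n+1}.\]
Then $G_K$ is the piecewise linear function that agrees with $aG(z/a)$ at the integers. In particular
\[G_K(a)=aG(1),\qquad\sum na_n=G_K(0)=0,\qquad\tau(K)=aU_G(1/a)=O(1)\]
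as $a\to\infty$.

The difference $G_K(z)-aG(z/a)$ is $O(1/a)$, and it is supported on an interval of length $O(a)$. So $U_{G_K}(s)=aU_G(s/a)+O(1)$ uniformly for $s\ge1$. By \eqref{eq:ups}, the bound from $\Upsilon$ is at most $a\sup|U_G|+O(1)$.

We have $a_n=O(1/a)$ and $a_n-a_{n-1}=O(1/a^2)$, and only indices $n=O(a)$ occur. Lemma~\ref{lem:sig} and summation by parts give
\[-\tfrac12\sigma_\omega(K)=2\theta(1-\theta)\tau(K)+\sum_n\bigl(na_n-(n-1)a_{n-1}\bigr)f(n\theta)+O\Bigl(\sum_n|a_n|\Bigr)=O(1).\]

Thus $b(K)\le a\sup|U_G|+O(1)$, and for large $a$
\[|G_K(a)|/6>C\,b(K).\]
Both sides are continuous and homogeneous in the finitely many coefficients $a_n$. So the inequality also holds for some $K$ with integer coefficients. The theorem now follows from \eqref{eq:new} and from lemma~\ref{lem:nu} applied to $K$ and $-K$. \qed

\subsection{Conjectures}

Feller and Krcatovich \cite{FK} showed that $\Upsilon$ of an algebraic knot is the sum of the functions $\Upsilon_{T_{m,m+1}}$ over its multiplicity sequence. We expect the same of $\tau_W$.

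\begin{conjecture}
Equality holds in theorem~\ref{thm:main}(3).
\end{conjecture}

This would extend corollary~\ref{cor:mult} to all connected sums of algebraic knots. Theorem~\ref{thm:main}(2) proves it for the torus knots $T_{n,nk\pm1}$.

The polynomial $xy$ corresponds to $\mathfrak{gl}(1|1)$ \cite{OR22}. This suggests that $\Upsilon$ itself comes from the simplest singular curve.

\begin{conjecture}
Let $W=xy+t^px+t^qy$ with $0<p\le q$. Then
\[\tau_W(K)=-\frac{p+q}2\,\Upsilon_K\Bigl(\frac{2p}{p+q}\Bigr)\]
for every knot $K$, where $\Upsilon$ is taken with rational coefficients.
\end{conjecture}

\end{document}
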